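# Julia Robinson's question on totally real integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1962 Julia Robinson asked whether the invariant now called the JR-number is attained as a minimum for the ring of integers of every totally real field. We show that the answer is no. Every real number $\lambda\ge4$ is the JR-number of such a ring, both attained and not attained. The proof adapts the split-prime towers of Checcoli and Fehm. We then prove the statement that a positive answer would have implied: every ring of totally real algebraic integers is undecidable. One formula defines $\mathbb N$ in all these rings, and more generally in every ring of algebraic integers contained in a finite extension of a totally real field.

## 1. Introduction

All fields lie in $\overline{\mathbb Q}$ unless they are completions, rings contain $1$, and $\mathbb N=\{0,1,2,\dots\}$. We write $\mathcal O_K$ for the ring of integers of $K$, and $\overline{\mathbb Z}$ for the ring of all algebraic integers. The *span* $\operatorname{sp}(\alpha)$ of a totally real number $\alpha$ is its largest conjugate minus its smallest.

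Let $R$ be a ring of totally real algebraic integers and $I$ an interval, of length $|I|$. Let $R(I)$ be the set of elements of $R$ whose conjugates all lie in $I$. Put
$$J(R)=\{t>0: R((0,t))\text{ is infinite}\},\qquad \operatorname{JR}(R)=\inf J(R)\in[4,\infty].$$
The ring has the *JR property* if $J(R)$ is empty or has a least element.

J. Robinson [R2] showed that if $\mathcal O_K$ has this property, then $\mathbb N$ is first-order definable in $\mathcal O_K$, so $\mathcal O_K$ is undecidable. Her work leads to three questions.

1. (Robinson [R2]; see [VV2, Problem 1.1].) Does $\mathcal O_K$ have the JR property for every totally real field $K$?
2. (Vidaux–Videla [VV1, Question 1.5].) Which real numbers occur as $\operatorname{JR}(\mathcal O_K)$?
3. Is $\mathcal O_K$ undecidable for every totally real field $K$?

### Previous results

Robinson gave examples with JR-number $4$ and $\infty$. Gillibert and Ranieri [GR] found infinitely many other values. These have degree at most $2$ over $\mathbb Q$, and all are attained. Vidaux and Videla [VV1] constructed rings without the JR property, but those rings are not known to be integrally closed. Pazuki, Technau and Widmer [PTW] solved the analogues of Questions 1 and 2 for fields that need not be totally real, and recorded the original questions as open. In November 2026, Mazur, Rubin and Shlapentokh [MRS2] answered Question 1 positively for abelian $K/\mathbb Q$, using a theorem of Bajpai, Das, Kedlaya and Mello.

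Undecidability was known for totally real rings with the JR property or with the "isolation property" of [VV1]. The main further classes of undecidable rings $\mathcal O_L$ were the following.

- $L$ is *not big*, meaning that some positive integer divides the degree of no number field inside $L$ (Mazur–Rubin–Shlapentokh [MRS1]).
- $L$ is totally real, or a totally imaginary quadratic extension of a totally real field, and infinitely many roots of unity have bounded degree over $L$ (Springer [S2]; see also [S1]).
- $L/\mathbb Q$ is abelian [MRS2].

### New results

We answer all three questions.

**Theorem A.** Let $\lambda$ be a real number, and let $I$ range over bounded open intervals.

1. If $\lambda\ge4$, there is a totally real Galois extension $K/\mathbb Q$ such that $\mathcal O_K(I)$ is infinite if and only if $|I|>\lambda$. Moreover, every element of $\mathcal O_K\setminus\mathbb Z$ has span greater than $\lambda$.
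2. If $\lambda>4$, there is a totally real Galois extension $K/\mathbb Q$ such that $\mathcal O_K(I)$ is infinite if and only if $|I|\ge\lambda$.

When $\lambda>4$, both fields can be chosen to have finite local degree at every prime.

**Corollary.** As $K$ ranges over totally real fields, the sets $J(\mathcal O_K)$ are exactly
$$\varnothing,\qquad[\lambda,\infty),\qquad(\lambda,\infty)\qquad(\lambda\ge4).$$
In particular, Robinson's question has a negative answer.

For the fields in Theorem A(1), every finite set $\mathcal O_K(I)$ has at most $\lambda+1$ elements. Robinson's method needs arbitrarily large finite sets of this form, so it fails for these fields. Her conclusion nevertheless holds, and in much greater generality.

Call a subring $R\subseteq\overline{\mathbb Z}$ *admissible* if there are fields $k\subseteq L$ such that $k$ is totally real, $R\subseteq L$, and some positive integer divides the degree of no finite subextension of $L/k$.

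**Theorem B.** There is one parameter-free formula in the language of rings that defines $\mathbb N$ in every admissible ring. Hence every admissible ring has undecidable first-order theory.

The case $L=k$ answers Question 3, for all rings of totally real integers. The case $k=\mathbb Q$ covers the non-big fields of [MRS1]. The case $[L:k]\le2$ covers the fields in the undecidability theorems of [S1, S2, MRS2]. The theorem also applies to every finite extension of a totally real field, and to every pro-$\ell$ extension of such an extension. Some hypothesis is necessary, because $\overline{\mathbb Z}$ is decidable [vdD]. We make no claim about existential theories.

### The idea

Checcoli and Fehm [CF] construct infinite extensions with the Northcott property from one observation. In any number field, the sum of $(\log p)/p$ over the totally split primes diverges. At each stage of a tower one can therefore choose a new block of split primes of large total weight, and require the next stage to split at them too.

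We stop this divergent sum at a prescribed finite value. The weight of the block then determines a sharp threshold for spans. There are finitely many algebraic integers below the threshold, up to translation, and by a theorem of Rumely there are infinitely many above it. A few very large primes remove the finitely many exceptions while barely moving the threshold. Since a new block is chosen at each stage, the thresholds can approach $\lambda$ from either side.

Sections 2 and 3 prove Theorem A. Sections 4 and 5 prove Theorem B and are independent of them. We use two elementary facts throughout.

- **(F1)** An algebraic integer whose conjugates all have absolute value less than $1$ is zero.
- **(F2)** There are only finitely many algebraic integers of bounded degree with bounded conjugates.

## 2. The threshold attached to local conditions

A *local datum* is a family $\Sigma=(E_p)_{p\in S}$, where $S$ is a finite, possibly empty, set of primes and each $E_p/\mathbb Q_p$ is a finite Galois extension. Let $e_p$ be its ramification index and $q_p$ the size of its residue field. Define
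$$w(\Sigma)=4\prod_{p\in S}p^{1/(e_p(q_p-1))}.$$
Let $T_\Sigma$ be the set of totally real algebraic numbers whose minimal polynomial splits into linear factors over $E_p$ for every $p\in S$. It is a Galois extension of $\mathbb Q$. Write $\mathcal O_\Sigma$ for its ring of integers.

We quote the following case of the Fekete–Szegő theorem with splitting conditions.

**Theorem 2.1 (Rumely [Ru2], [Ru3, Theorem 0.3]).** If $I$ is a compact interval with $|I|>w(\Sigma)$, then $\mathcal O_\Sigma(I)$ is infinite.

To obtain this form, apply [Ru3, Theorem 0.3] to $\mathbb P^1/\mathbb Q$ with the single pole $\infty$. Take the set $I$ at the real place, the valuation ring of $E_p$ at each $p\in S$, and the closed unit disc of $\mathbb C_p$ at every other prime. These sets have capacities $|I|/4$, $p^{-1/(e_p(q_p-1))}$ and $1$ respectively (see [Ru1]). The global capacity is their product, which is $|I|/w(\Sigma)>1$. The theorem then gives infinitely many algebraic numbers whose conjugates lie in the chosen set at every place.

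The converse is a case of the adelic Fekete theorem. We include a proof, which uses the $p$-adic discriminant count of Bombieri and Zannier [BZ].

**Lemma 2.2.** If $0<a<w(\Sigma)$, then the elements of $\mathcal O_\Sigma$ of span at most $a$ form finitely many classes under translation by $\mathbb Z$.

*Proof.* Let $\alpha$ be such an element, of degree $n\ge2$, with conjugates $\alpha_1,\dots,\alpha_n$. Then $\Delta=\prod_{i\ne j}(\alpha_i-\alpha_j)$ is a nonzero rational integer.

For $p\in S$, view the $\alpha_i$ in the valuation ring of $E_p$, and let $\pi$ be a uniformizer. There are $q_p^h$ residue classes modulo $\pi^h$. By the Cauchy–Schwarz inequality, at least $n^2/q_p^h-n$ ordered pairs $i\ne j$ satisfy $\alpha_i\equiv\alpha_j\pmod{\pi^h}$. Hence
$$e_p\operatorname{ord}_p\Delta\ \ge\sum_{1\le h\le\sqrt n}\Big(\frac{n^2}{q_p^h}-n\Big)=\frac{n^2}{q_p-1}-o(n^2).$$
Combining these bounds for $p\in S$ gives
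$$|\Delta|^{1/(n(n-1))}\ge w(\Sigma)/4-o(1).$$
On the other hand, a real interval of length $a$ has transfinite diameter $a/4$, so
$$|\Delta|^{1/(n(n-1))}\le a/4+o(1).$$
Both error terms tend to zero as $n\to\infty$, uniformly in $\alpha$. Since $a<w(\Sigma)$, the degree $n$ is bounded. After translation by an integer, all conjugates of $\alpha$ lie in $[0,a+1]$. Now apply (F2). ∎

## 3. Proof of Theorem A

The following proposition provides one step of the tower.

**Proposition 3.1.** Let $\Sigma=(E_p)_{p\in S}$ be a local datum, and let $F\subseteq T_\Sigma$ be a finite Galois extension of $\mathbb Q$. Let $w(\Sigma)\le a<b$. Then there is a finite Galois extension $F'/\mathbb Q$ with $F\subseteq F'\subseteq T_\Sigma$ such that:

- (i) every element of $\mathcal O_{F'}\setminus F$ has span greater than $a$;
- (ii) every open interval of length $b$ contains all the conjugates of some element of $\mathcal O_{F'}\setminus F$.

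*Proof.* Let $\mathcal P$ be the set of primes outside $S$ that split completely in $F$. For a finite set $U\subset\mathcal P$, let $\Sigma_U$ be the datum obtained from $\Sigma$ by adding $E_p=\mathbb Q_p$ for each $p\in U$. Then
$$F\subseteq T_{\Sigma_U}\subseteq T_\Sigma,\qquad \log w(\Sigma_U)=\log w(\Sigma)+\sum_{p\in U}\frac{\log p}{p-1}.$$

*Step 1: placing the threshold.* By Chebotarev's theorem, $\mathcal P$ has positive density. So $\sum_{p\in\mathcal P}(\log p)/(p-1)$ diverges (compare [CF, Proposition 2.1]), while its terms tend to zero.

Consider only those $p\in\mathcal P$ with $(\log p)/(p-1)<\log(b/a)$. Starting from the empty set, add such primes one at a time until $w(\Sigma_U)$ first exceeds $a$. The resulting set $U_0$ satisfies
$$a<w(\Sigma_{U_0})<b.$$

*Step 2: removing the exceptions.* By Lemma 2.2, the elements of $\mathcal O_{\Sigma_{U_0}}\setminus F$ of span at most $a$ are the integer translates of finitely many numbers $\beta_1,\dots,\beta_r$.

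Let $N_j$ be the Galois closure of $F(\beta_j)$ over $\mathbb Q$. A prime splits completely in both $F$ and $\mathbb Q(\beta_j)$ exactly when it splits completely in $N_j$. These primes have density $1/[N_j:\mathbb Q]$, which is less than $1/[F:\mathbb Q]$ because $\beta_j\notin F$. So infinitely many primes of $\mathcal P$ fail to split completely in $\mathbb Q(\beta_j)$.

Choose one such prime $\ell_j$ for each $j$. Take the $\ell_j$ so large that $U=U_0\cup\{\ell_1,\dots,\ell_r\}$ still satisfies $w(\Sigma_U)<b$. Then $T_{\Sigma_U}$ is contained in $T_{\Sigma_{U_0}}$ and contains no integer translate of any $\beta_j$. Therefore
$$\operatorname{sp}(\alpha)>a\quad\text{for every }\alpha\in\mathcal O_{\Sigma_U}\setminus F.\tag{1}$$

*Step 3: adding new elements.* Choose a positive integer $N$ with $b-2/N>w(\Sigma_U)$. For $j\in\mathbb Z$, put
$$I_j=\Big[\frac jN,\ \frac jN+b-\frac2N\Big].$$
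The set $\mathcal O_{\Sigma_U}(I_j)$ is infinite by Theorem 2.1, and $\mathcal O_F(I_j)$ is finite by (F2). So for $0\le j<N$ we can choose $\gamma_j\in\mathcal O_{\Sigma_U}(I_j)\setminus F$.

Let $F'$ be the Galois closure of $F(\gamma_0,\dots,\gamma_{N-1})$ over $\mathbb Q$. Since $T_{\Sigma_U}$ is Galois over $\mathbb Q$, it contains $F'$. Thus $F'\subseteq T_\Sigma$, and (i) follows from (1).

Given an interval $(s,s+b)$, choose $j\in\mathbb Z$ with $s<j/N\le s+1/N$. Then $I_j\subset(s,s+b)$, and $I_j$ is an integer translate of one of $I_0,\dots,I_{N-1}$. Translating the corresponding $\gamma_i$ proves (ii). ∎

*Proof of Theorem A.* For $n\ge1$, set
$$
(a_n,b_n)=
\begin{cases}
\big(\lambda,\ \lambda+\frac1n\big)&\text{for part (1)},\\[2pt]
\big(\lambda-\frac{\lambda-4}{n+1},\ \lambda\big)&\text{for part (2)}.
\end{cases}
$$
In both cases $a_n<b_n$, and $(a_n)$ is nondecreasing. If $\lambda>4$, then $a_1>4$.

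We construct local data $\Sigma_n$ with $w(\Sigma_n)\le a_1$, and finite Galois extensions $K_n\subseteq T_{\Sigma_n}$ of $\mathbb Q$. Start with the empty datum $\Sigma_0$ and $K_0=\mathbb Q$. Given $\Sigma_{n-1}$ and $K_{n-1}$, define $\Sigma_n$ as follows.

- If $\lambda=4$, let $\Sigma_n$ be empty.
- If $\lambda>4$, we maintain the strict inequality $w(\Sigma_n)<a_1$, which holds for $n=0$. Let $p$ be the $n$-th prime. Let $E_p$ be the compositum of a completion of $K_{n-1}$ above $p$ with the unramified extension of $\mathbb Q_p$ of degree $f$. Add $E_p$ to $\Sigma_{n-1}$ to obtain $\Sigma_n$. The new factor in $w$ tends to $1$ as $f\to\infty$, so we can choose $f$ with $w(\Sigma_n)<a_1$.

In either case $K_{n-1}\subseteq T_{\Sigma_n}$. Apply Proposition 3.1 to $\Sigma_n$, $K_{n-1}$, $a_n$ and $b_n$, and call the resulting field $K_n$.

The union $K=\bigcup_nK_n$ is totally real and Galois over $\mathbb Q$. It lies in $T_{\Sigma_n}$ for every $n$, since $K_m\subseteq T_{\Sigma_m}\subseteq T_{\Sigma_n}$ for $m\ge n$. So if $\lambda>4$, it has finite local degree at every prime.

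*Part (1).* Every $\alpha\in\mathcal O_K\setminus\mathbb Z$ lies in $K_n\setminus K_{n-1}$ for some $n$, so $\operatorname{sp}(\alpha)>a_n=\lambda$. Hence $\mathcal O_K(I)=I\cap\mathbb Z$ whenever $|I|\le\lambda$. If $|I|>\lambda$, then $|I|\ge b_n$ for all large $n$. For each such $n$, the set $\mathcal O_K(I)$ meets $K_n\setminus K_{n-1}$. It is therefore infinite.

*Part (2).* If $|I|\ge\lambda$, then $\mathcal O_K(I)$ meets every $K_n\setminus K_{n-1}$, so it is infinite. If $|I|<\lambda$, choose $n$ with $a_n\ge|I|$. Every element of $\mathcal O_K\setminus K_{n-1}$ has span greater than $a_n$. So $\mathcal O_K(I)\subseteq K_{n-1}$, and this set is finite by (F2). ∎

*Proof of the Corollary.* The set $J(\mathcal O_K)$ is upward closed. It lies in $[4,\infty)$ by Lemma 2.2 applied to the empty datum. So it has one of the listed forms.

The field $\mathbb Q$ gives $\varnothing$. The field of all totally real numbers gives $[4,\infty)$, because it contains the numbers $2+2\cos(2\pi/n)$ for $n\ge3$. Theorem A gives all the remaining sets. ∎

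The restriction $\lambda>4$ in the statement about local degrees is necessary. By Lemma 2.2, a totally real Galois field with finite local degree at even one prime has JR-number greater than $4$.

## 4. Defining $\mathbb N$ from total positivity

Intervals alone need not cut out large finite sets. An interval together with one divisibility condition always does. The principle that a congruence and a size bound force an equality goes back, in this subject, to J. Robinson [R1] and Denef [D].

**Proposition 4.1.** Let $R\subseteq\overline{\mathbb Z}$ be a ring. Let $P$ be a set with $\mathbb N\subseteq P\subseteq R$, such that all conjugates of all elements of $P$ are real and nonnegative. For $x,c,z\in R$, put
$$X(x,c,z)=\{y\in P:\ x-y\in P\ \text{ and }\ z\in(c+y)R\}.$$
Then $x\in R$ belongs to $\mathbb N$ if and only if there are $c,z\in R$ such that
$$x\in X(x,c,z)\quad\text{and}\quad y-1\in X(x,c,z)\ \text{ for every nonzero }y\in X(x,c,z).\tag{2}$$

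*Proof.* Suppose that (2) holds and $x\notin\mathbb N$. Then $x-j\neq0$ for every $j\in\mathbb N$. By induction, $x-j\in X(x,c,z)\subseteq P$ for every $j\in\mathbb N$. For large $j$ the conjugates of $x-j$ are negative, a contradiction.

Conversely, let $x=n\in\mathbb N$. Put
$$Q(Y)=\prod_{j=0}^n(j-Y),\qquad c=n^{n+1}+1,\qquad z=Q(-c)=\prod_{j=0}^n(c+j).$$
We claim that $X(n,c,z)=\{0,1,\dots,n\}$, which implies (2). Each of $0,\dots,n$ clearly belongs to $X(n,c,z)$.

Let $y\in X(n,c,z)$. Since $y$ and $n-y$ lie in $P$, all conjugates of $y$ lie in $[0,n]$. Also
$$Q(y)\equiv Q(-c)=z\equiv0\pmod{(c+y)R},$$
so $Q(y)/(c+y)$ is an algebraic integer. Each of its conjugates has absolute value at most $n^{n+1}/c<1$. By (F1), $Q(y)=0$, and so $y\in\{0,\dots,n\}$. ∎

If $R$ is totally real, take $P$ to be the set of sums of four squares in $R$. It contains $\mathbb N$ by Lagrange's theorem. Condition (2) is then first-order, so Question 3 is already answered.

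## 5. Proof of Theorem B

It remains to define, uniformly in admissible rings, a set of totally real elements that contains $\mathbb N$. Our formula is modelled on the unit congruence $\delta-1\equiv x(\varepsilon-1)\bmod(\varepsilon-1)^2$ of [MRS1]. We replace the units by the points of a conic whose real locus is compact. Congruence conditions are used to eliminate torsion in a related way in [S1].

For $d\in\{1,2\}$ and a commutative ring $B$, let
$$G_d(B)=\{(u,v)\in B^2:u^2+dv^2=1\}.$$
This is an abelian group with identity $(1,0)$ and law
$$(u,v)(u',v')=(uu'-dvv',\ uv'+u'v).$$
For $m\in B$, let $G_d(B,m)$ be the kernel of $G_d(B)\to G_d(B/mB)$. For two elements of this kernel,
$$uv'+u'v-(v+v')=(u-1)v'+(u'-1)v\in m^2B.$$
Therefore
$$G_d(B,m)\to B/m^2B,\quad(u,v)\mapsto v,\quad\text{is a group homomorphism.}\tag{3}$$

Let $\tau(x)$ be the following condition on an element $x$ of a ring $R$.

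> For $d=1$ and $d=2$, for every $m\in R$ and every $(u,v)\in G_d(R,m)$, there is $(u',v')\in G_d(R,m)$ with $v'\equiv xv\pmod{m^2R}$.

This is a parameter-free first-order formula. Every $n\in\mathbb N$ satisfies it: by (3), we can take $(u',v')=(u,v)^n$.

**Lemma 5.1.** Let $x$ be an algebraic integer that is not totally real, and let $A=\mathbb Z[x]$. Then there is $d\in\{1,2\}$ such that $G_d(A,m)$ is infinite for every positive integer $m$.

*Proof.* The ring $A/mA$ is finite, so it suffices to find $d$ with $G_d(A)$ infinite. Let $F=\mathbb Q(x)$ have signature $(r_1,r_2)$, so that $r_2\ge1$.

Suppose that $\sqrt{-2}\notin F$. Then $A[\sqrt{-2}]$ is an order in a totally imaginary field of degree $2(r_1+2r_2)$. By Dirichlet's theorem, its unit group has rank $r_1+2r_2-1$. The norm maps this group to $A^\times$, which has rank $r_1+r_2-1$. The kernel is $G_2(A)$, and it has rank at least $r_2$.

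Suppose that $\sqrt{-2}\in F$. Choose a positive integer $c$ with $c\sqrt{-2}\in A$. The Pell equation $u^2-2c^2y^2=1$ has infinitely many integer solutions. Each gives a point $(u,cy\sqrt{-2})\in G_1(A)$. ∎

**Proposition 5.2.** If $R$ is admissible, then every $x\in R$ satisfying $\tau(x)$ is totally real.

*Proof.* Let $k\subseteq L$ be as in the definition of admissibility. There are a prime $p$ and an integer $s\ge0$ such that
$$\operatorname{ord}_p[L':k]\le s\quad\text{for every finite subextension }L'/k\text{ of }L/k.\tag{4}$$
Otherwise every prime power would divide such a degree. Taking composita, so would every positive integer.

Suppose that $x$ satisfies $\tau$ but is not totally real. Put $A=\mathbb Z[x]\subseteq R$, and take $d$ from Lemma 5.1. Let $M=k(x)$ and $r=[M:k]$. Let $\xi_0,\dots,\xi_{r-1}$ be the basis of $M/k$ dual to $1,x,\dots,x^{r-1}$ under the trace form. Choose a positive integer $D$ such that every $D\xi_j$ is an algebraic integer and $D\mathcal O_{\mathbb Q(x)}\subseteq A$. Put
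$$e_0=s+2\operatorname{ord}_pD+2.$$
We will prove that
$$G_d(A,p^e)=G_d(A,p^{e+1})\quad\text{for all }e\ge e_0.\tag{5}$$
Since $\bigcap_ep^eA=0$, this forces $G_d(A,p^{e_0})$ to be trivial, contradicting Lemma 5.1.

Fix $e\ge e_0$, put $m=p^e$, and let $(u,v)\in G_d(A,m)$. Starting from $g_0=(u,v)$ and applying $\tau(x)$ repeatedly, we obtain points
$$g_j=(u_j,v_j)\in G_d(R,m),\qquad v_j\equiv x^jv\pmod{m^2R}\qquad(0\le j<r).$$
Let $L'\subseteq L$ be the finite extension of $M$ generated by their coordinates, and put $h=[L':M]$. By (4), $\operatorname{ord}_ph\le s$.

For each $j$, form the product
$$(U_j,V_j)=\prod_\sigma\sigma(g_j)\in G_d(\overline{\mathbb Z},m),$$
where $\sigma$ runs over the $k$-embeddings of $L'$ into $\overline{\mathbb Q}$. The group is commutative, so this point is fixed by $\operatorname{Gal}(\overline{\mathbb Q}/k)$. Hence $U_j$ and $V_j$ lie in the totally real field $k$.

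Since $U_j^2+dV_j^2=1$, every conjugate of $V_j$ has absolute value at most $1$. But $V_j/m$ is an algebraic integer and $m>1$. So $V_j=0$ by (F1).

Now apply (3) with $B=\overline{\mathbb Z}$. As $x^jv\in M$, we get
$$0=V_j\equiv\operatorname{Tr}_{L'/k}(v_j)\equiv\operatorname{Tr}_{L'/k}(x^jv)=h\operatorname{Tr}_{M/k}(x^jv)\pmod{m^2\overline{\mathbb Z}}.$$
Since $v=\sum_j\operatorname{Tr}_{M/k}(x^jv)\,\xi_j$, the number $Dhv/m^2$ is an algebraic integer. It lies in $\mathbb Q(x)$, so
$$D^2hv\in p^{2e}A.$$
The $\mathbb Z$-module $A$ is free, and $\operatorname{ord}_p(D^2h)\le e_0-2\le e-2$. It follows that $v\in p^{e+1}A$.

Finally, the equation $u^2+dv^2=1$ gives
$$2(u-1)=-(u-1)^2-dv^2\in p^{2e}A.$$
Hence $u-1\in p^{2e-1}A\subseteq p^{e+1}A$, because $e\ge2$. This proves (5). ∎

*Proof of Theorem B.* Let $R$ be admissible, and put
$$P=\{y_1^2+y_2^2+y_3^2+y_4^2:\ y_i\in R\text{ and }\tau(y_i)\text{ holds for }i=1,\dots,4\}.$$
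Every natural number satisfies $\tau$, so $\mathbb N\subseteq P$ by Lagrange's theorem. By Proposition 5.2, all conjugates of elements of $P$ are real and nonnegative. Thus Proposition 4.1 applies.

Substituting the definition of $P$ into "there exist $c,z$ such that (2) holds" gives a parameter-free formula that defines $\mathbb N$ in $R$. This formula does not depend on $R$. Relativizing quantifiers to it reduces the theory of $(\mathbb N,+,\cdot)$ to the theory of $R$, which is therefore undecidable. ∎
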